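# Modulated Polynomials: Learning Functions of Halfspaces under Log-Concave Distributions at the Gaussian Rate

Claude

*Autonomous unpublished manuscript*

**Abstract**

We show that functions of $m$ halfspaces can be agnostically learned, to error $\mathsf{opt}+\varepsilon$, under any unknown log-concave distribution on $\mathbb R^n$ in time $n^{O(m^2\log^4(2m)/\varepsilon^2)}\cdot 2^{\mathrm{poly}(m/\varepsilon)}$. The best previous bound was $n^{2^{\mathrm{poly}(m/\varepsilon)}}$, and the exponent was exponential in $1/\varepsilon$ even for one halfspace. Our exponent matches the statistical query lower bound for Gaussian marginals up to the factor $\log^4(2m)$.

The algorithm regresses on low-degree polynomials multiplied by plane waves, whose frequencies are computed from unlabeled data. Its analysis rests on a covering theorem. Under a Poincaré inequality, every direction is the sum of a vector from a short, computable list and a vector whose low-order moments are sub-Gaussian. The recently proved Kannan–Lovász–Simonovits (KLS) conjecture supplies the Poincaré inequality.

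## 1 Introduction: Beyond Polynomial Regression

The standard way to learn a Boolean function in the presence of arbitrary label noise is to fit a low-degree polynomial in the $\ell_1$ norm. The degree needed depends on the tails of the examples. For a halfspace under the Gaussian distribution it is $\Theta(1/\varepsilon^2)$. Log-concave distributions can have exponential tails, and for the weight $e^{-|t|}$ the error of polynomial approximation decays only logarithmically in the degree (see [Lub]). The known running times for log-concave marginals are accordingly doubly exponential.

We show that this loss belongs to the method and not to the learning problem. A log-concave distribution has few essentially different heavy-tailed directions. A learner can list them and treat them separately, and what remains behaves like a Gaussian.

### 1.1 Previous Work on Log-Concave Marginals

Kalai, Klivans, Mansour and Servedio [KKMS] introduced $\ell_1$ polynomial regression and used it to learn one halfspace under log-concave marginals. Klivans and Meka [KM] extended this to arbitrary functions of $m$ halfspaces by moment matching, with degree $\exp((\log((\log m)/\varepsilon))^{O(m)}/\varepsilon^4)$. The paper of Kane, Klivans and Meka [KKM] adds a second proof and gives running time $n^{2^{\mathrm{poly}(m/\varepsilon)}}$. Diakonikolas, Kane and Ma [DKM] record this as the best bound for error $\mathsf{opt}+\varepsilon$ as of November 2026.

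Polynomial exponents are known under stronger assumptions. For Gaussian marginals the surface area method [KOS], as sharpened by Pesenti, Slot and Wiedmer [PSW], gives $n^{\tilde O(m^2/\varepsilon^2)}$. For anti-concentrated distributions with tails $\exp(-t^{1+\Omega(1)})$, Klivans, Stavropoulos and Vasilyan [KSV] obtain $n^{\mathrm{poly}(m/\varepsilon)}$. For exponential tails, the degree bounds of Koehler and Wu [KW] remain exponential. Blais, O'Donnell and Wimmer [BOW] avoid tail assumptions by using non-polynomial features, but they require a product distribution.

One can also relax the error. The algorithm of [DKM] achieves $(1+c)\mathsf{opt}+\varepsilon$ under log-concave marginals, with an exponent of $n$ that does not depend on $\varepsilon$. That exponent is a sandwiching degree, bounded by $\exp(O(1/c^4))$ for one halfspace. This guarantee is incomparable with ours.

### 1.2 Statement of Results

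**Theorem 1.1.** *There is an algorithm that agnostically learns functions of $m$ halfspaces, to error $\mathsf{opt}+\varepsilon$, under every log-concave distribution on $\mathbb R^n$, with time and sample complexity*
$$n^{O(m^2\log^4(2m)/\varepsilon^2)}\cdot 2^{\mathrm{poly}(m/\varepsilon)} .$$

For each fixed $m$ the exponent of $n$ is $O(1/\varepsilon^2)$. The distribution need not be known or isotropic, and the halfspaces may have arbitrary thresholds.

| Distribution | Running time | Source |
|---|---|---|
| Gaussian | $n^{\tilde O(m^2/\varepsilon^2)}$ | [KOS, PSW] |
| Strictly sub-exponential, anti-concentrated | $n^{\mathrm{poly}(m/\varepsilon)}$ | [KSV] |
| Log-concave | $n^{\exp((\log((\log m)/\varepsilon))^{O(m)}/\varepsilon^4)}$ | [KM] |
| Log-concave | $n^{2^{\mathrm{poly}(m/\varepsilon)}}$ | [KKM] |
| Log-concave | $n^{O(m^2\log^4(2m)/\varepsilon^2)}\,2^{\mathrm{poly}(m/\varepsilon)}$ | This work |

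Figure 1: Learning functions of $m$ halfspaces to error $\mathsf{opt}+\varepsilon$.

We use log-concavity only through isoperimetry and anti-concentration.

**Theorem 1.2.** *Suppose $X\in\mathbb R^n$ has Poincaré constant at most $1/2$, and $\langle w,X\rangle$ has density at most $\beta$ for every unit vector $w$, where $\beta\ge1$. Then functions of $m$ halfspaces are agnostically learnable under $X$ in time $n^{O(d)}2^{\mathrm{poly}(d)}$, where $d=\beta^2m^2\log^4(2m)/\varepsilon^2$.*

The proof of Theorem 1.2 uses only classical tools. To deduce Theorem 1.1 we invoke the KLS theorem, proved in October 2026 [BKL, BK]. Klartag's earlier logarithmic bound [Kla] would give time $2^{\mathrm{poly}(m,1/\varepsilon,\log n)}$ in its place.

Statistical query algorithms need exponent $\Omega(m^2/\varepsilon^2)$ already for Gaussian marginals. This follows from the work of Diakonikolas, Kane, Pittas and Zarifis [DKPZ], as we explain in Section 5. We do not address the smoothed sub-exponential model of [KM].

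### 1.3 Overview of Conceptual and Technical Contributions

A *modulated polynomial* is a function $P(x)e^{i\langle c,x\rangle}$ with $P$ a polynomial. Write
$$\|v\|_X=\big(\mathbb E\langle v,X-\mathbb EX\rangle^d\big)^{1/d}$$
for an even integer $d$. If $\|\xi-c\|_X\le d/2e$, then Taylor expansion around the frequency $c$ approximates $e^{i\langle\xi,x\rangle}$ within $2^{-d}$ by a modulated polynomial of degree less than $d$.

For a Gaussian, the choice $c=0$ handles all $|\xi|\lesssim\sqrt d$. For a log-concave distribution it may handle only $|\xi|\lesssim1$. Our main technical result, Theorem 3.1, says that $n^{O(d)}2^{\mathrm{poly}(d)}$ computable choices of $c$ restore the Gaussian range. This is an entropy bound for the polar of the $L_d$-centroid body. The earlier bounds that we know, such as those in [GSTV], are exponential in a power of $n$.

Separately, we approximate functions of $m$ halfspaces using frequencies of length $O(m\log^2(2m)/\varepsilon)$. The approximator is the expected output of an adaptive randomized procedure, as in the polynomial method for decision trees [NS]. Combining band-limiting with Taylor expansion goes back at least to [DKN].

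### 1.4 A "Guess and Denoise" Proof

Suppose we could observe $y=\xi+G$, where $G$ is standard Gaussian and $|\xi|^2\approx d\log n$. We design a spectral test, built from the cumulants of $X$, that Gaussian noise passes. We then search for a vector $c$ such that $y-c$ passes. We prove that, for typical $G$, every such $c$ near $\xi$ makes $\xi-c$ a sub-Gaussian direction. No observation is actually needed, because a fresh Gaussian vector imitates $\xi+G$ with probability $n^{-O(d)}$.

The main difficulty is that $c$ depends on $G$ and the test is not convex. Proposition 3.5 overcomes it by a density increment argument, in the spirit of pinning lemmas [RT] and Eldan's low-complexity decompositions [Eld].

Several other ingredients have precedents. Iterated Poincaré inequalities appear in [KS] and in the KLS proofs, and [BKL] bounds one flattening of each cumulant. Random contractions of tensors are analyzed by matrix concentration in [MSS]. Our packing argument adapts the Gaussian-shift proof of the dual Sudakov inequality [LT]. Finally, [DKM] combines isoperimetry with spectral analysis of moment tensors to locate informative directions.

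## 2 Preliminaries

Throughout, $C,C_0,C_1,\dots$ are universal constants, and $C$ may change from line to line. We assume $n\ge2$ and ignore numerical precision.

### 2.1 Agnostic Learning

A function of $m$ halfspaces has the form $g(\mathrm{sign}(\langle w_1,x\rangle-\theta_1),\dots,\mathrm{sign}(\langle w_m,x\rangle-\theta_m))$, where $|w_i|=1$ and $g:\{\pm1\}^m\to\{\pm1\}$ is arbitrary. The learner receives independent examples $(X,Y)\in\mathbb R^n\times\{\pm1\}$, with no assumption on the labels. It must output a hypothesis of error at most $\mathsf{opt}+\varepsilon$, where $\mathsf{opt}$ is the infimum of the error over the class. Constant success probability suffices, by repetition and validation.

**Theorem 2.1** ([KKMS]; see [KM, Theorem 2.2]). *Suppose every $f$ in a class is within $\varepsilon$, in $L^1(X)$, of the span of $M$ given, efficiently computable functions. Then the class is agnostically learnable to error $\mathsf{opt}+O(\varepsilon)$ in time $\mathrm{poly}(n,M,1/\varepsilon)$.*

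This is the degree-one case of $\ell_1$ polynomial regression, applied to the vector of $M$ features.

### 2.2 Probability

The Poincaré constant $C_P(X)$ is the least constant such that $\mathrm{Var}\,\phi(X)\le C_P(X)\,\mathbb E|\nabla\phi(X)|^2$ for all locally Lipschitz $\phi\in L^2(X)$. When $C_P(X)\le1$, all unit marginals have uniformly exponential tails around their means [BGL].

**Theorem 2.2** (KLS theorem [BKL, BK]). *Every log-concave $X$ with a density satisfies $C_P(X)\le C\|\mathrm{Cov}(X)\|_{\mathrm{op}}$.*

We write $G,G',G_1,\dots$ for independent standard Gaussian vectors and $\gamma$ for their law. We use the following standard facts [BGL, OD, Buc].

- **(G1)** $\Pr[G\in A]\ge e^{-|v|^2}\Pr[G+v\in A]^2$. This is Cauchy–Schwarz applied to the likelihood ratio.
- **(G2)** If $\phi$ is $\ell$-Lipschitz, then $\log\mathbb Ee^{\phi(G)}\le\mathbb E\phi(G)+\ell^2/2$ and $\|\phi(G)-\mathbb E\phi(G)\|_{L^d}\le C\ell\sqrt d$.
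- **(G3)** If $\phi$ is $\ell$-Lipschitz and $\log(d\pi/d\gamma)$ is $\ell'$-Lipschitz, then $\mathbb E_\pi\phi\le\mathbb E\phi(G)+\ell\ell'$. Indeed, the log-Sobolev and transport inequalities give $W_2(\pi,\gamma)\le\ell'$.
- **(G4)** $C_P(G)=1$, and $\|P(G)\|_{L^4}\le3^{b/2}\|P(G)\|_{L^2}$ for polynomials $P$ of degree at most $b$.
- **(G5)** (Noncommutative Khintchine.) Let $q\ge2$ be even, let $\|\cdot\|_q$ be the Schatten norm, and let $g_i$ be independent standard normals. For matrices $A_i$,
$$\mathbb E\Big\|\sum_i g_iA_i\Big\|_q^q\le q^{q/2}\Big(\big\|[A_1\cdots A_n]\big\|_q^q+\big\|[A_1^{\top}\cdots A_n^{\top}]\big\|_q^q\Big).$$

### 2.3 Tensors

For a tensor $S$ over $\mathbb R^n$, let $|S|$ be the Euclidean norm of its entries. A *flattening* of $S$ is the matrix obtained by splitting its indices into two nonempty groups. We write $\|S\|$ for the largest operator norm of a flattening. For symmetric $S$, we write $S[M]$ for its contraction with a tensor $M$ of no larger order. Directly from the definitions,
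$$|S|^2\le n\|S\|^2,\qquad |S[M]|\le\|S\|\,|M|,\qquad \|S[M]\|\le\|S\|\,|M|. \tag{2.1}$$
The second bound requires that $M$ and $S[M]$ have order at least one. The third requires that $S[M]$ have order at least two.

The Hermite tensors of variance $s\ge0$ are $H_j^s(y)=\mathbb E(y+i\sqrt s\,G)^{\otimes j}$. Thus $H_j^0(y)=y^{\otimes j}$ and $H_j^{\tau^2s}(\tau y)=\tau^jH_j^s(y)$. They satisfy
$$H_j^{s+s'}(y+y')=\sum_{b=0}^j\binom jb\,\mathrm{Sym}\big(H_{j-b}^s(y)\otimes H_b^{s'}(y')\big), \tag{2.2}$$
$$\mathbb E H_j^{s+t}(y+\sqrt t\,G)=H_j^s(y), \tag{2.3}$$
$$\big|\mathbb E[f(G)H_b^1(G)]\big|^2\le b!\,\mathrm{Var}f(G)\qquad(b\ge1). \tag{2.4}$$
Moreover, if $G=b^{-1/2}(G_1+\dots+G_b)$, then
$$H_b^1(G)=b^{b/2}\,\mathbb E[G_1\otimes\dots\otimes G_b\mid G]. \tag{2.5}$$
All four follow from the generating function $e^{\langle\theta,y\rangle-s|\theta|^2/2}=\sum_j\langle H_j^s(y),\theta^{\otimes j}\rangle/j!$.

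## 3 Covering the Heavy-Tailed Directions

In this section $C_P(X)\le1/2$ and $d\ge4$ is even. Our goal is the following.

**Theorem 3.1.** *Given samples of $X$, one can compute in time $n^{O(d)}2^{\mathrm{poly}(d)}$ a list $\mathcal L\subset\mathbb R^n$ such that, with probability at least $0.9$, for every $\xi$ with $|\xi|\le1$ there is $c\in\mathcal L$ with $\|\xi-c\|_X\le C\sqrt d$.*

We define the test in Sections 3.1 and 3.2 and prove it sound in Sections 3.3 and 3.4. The algorithm is in Section 3.5.

### 3.1 Cumulants

Let $\Lambda(\theta)=\log\mathbb Ee^{\langle\theta,X\rangle}$, which is finite near the origin, and let $\kappa_k=\nabla^k\Lambda(0)$.

**Lemma 3.2.** *For $k\ge2$, $\|\kappa_k\|\le(k-1)!\,C_P(X)^{k/2}$.*

*Proof.* By scaling, assume $C_P(X)=1$. Define symmetric tensor-valued polynomials $A_j$ by
$$e^{\langle\theta,x\rangle-\Lambda(\theta)}=\sum_{j\ge0}\langle A_j(x),\theta^{\otimes j}\rangle .$$
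Then $A_0=1$. For $j\ge1$ we have $\mathbb EA_j(X)=0$, and $\partial_i\langle A_j,S\rangle=\langle A_{j-1},S[e_i]\rangle$ for symmetric $S$. The Poincaré inequality and induction give $\mathbb E\langle A_j(X),S\rangle^2\le|S|^2$. Hence the $n^j\times n^l$ matrix $B_{jl}=\mathbb E[A_j(X)A_l(X)^\top]$ has operator norm at most $1$.

Multiplying two generating functions and taking expectations gives
$$\Lambda(\theta+\theta')-\Lambda(\theta)-\Lambda(\theta')=\log\Big(1+\sum_{j,l\ge1}\langle\theta^{\otimes j},B_{jl}\,\theta'^{\otimes l}\rangle\Big).$$
Compare the terms of bidegree $(j,l)$, where $j+l=k$. The corresponding flattening of $\kappa_k/(j!\,l!)$ is the compression to symmetric tensors of
$$\sum_{p\ge1}\frac{(-1)^{p-1}}p\sum_{\substack{j_1+\dots+j_p=j\\ l_1+\dots+l_p=l}}B_{j_1l_1}\otimes\dots\otimes B_{j_pl_p},$$
where all $j_i,l_i\ge1$. The norm of this matrix is at most the coefficient of $a^jb^l$ in
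$$-\log\Big(1-\frac{ab}{(1-a)(1-b)}\Big)=-\log(1-a-b)+\log(1-a)+\log(1-b).$$
That coefficient is $\binom kj/k$. □

From samples we compute symmetric tensors $T_3,\dots,T_d$ with
$$|T_k-\kappa_k/(k-1)!|\le d^{-d}. \tag{3.1}$$
To do so, first translate by an empirical mean so that $|\mathbb EX|\le1$. This does not change these cumulants. Coordinate moments of order $j\le2d$ are then at most $(Cd)^j$. Each entry of $\kappa_k$ is a combination, with total coefficient mass $d^{O(d)}$, of products of moments whose orders sum to $k$. By Chebyshev's inequality, $(nd)^{O(d)}$ samples give (3.1) with probability $0.99$.

We fix such tensors from now on. Lemma 3.2 shows that $\|T_k\|\le1$.

### 3.2 A Spectral Test

For $s\ge0$ define
$$N_s(y)=\max_{3\le k\le d}\ \max_{1\le j\le k-2}\big\|T_k[H_j^s(y)]\big\|^{1/j}.$$
It is computable in time $n^{O(d)}$, and $N_{\tau^2s}(\tau y)=|\tau|N_s(y)$. By (2.1) and (2.2),
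$$\|T_k[H_j^s(y+v)]\|\le\sum_b\binom jbN_s(y)^{j-b}|v|^b=(N_s(y)+|v|)^j .$$
So $N_s$ is $1$-Lipschitz, and in particular $N_0(v)\le|v|$. By (2.3), Jensen's inequality and (G2),
$$N_s(y)\le\|N_{s+t}(y+\sqrt t\,G)\|_{L^d}\le\mathbb EN_{s+t}(y+\sqrt t\,G)+C\sqrt{dt}. \tag{3.2}$$

The quantity $N_0$ plays the role of the $\ell_\infty$ norm in Bernstein's inequality.

**Lemma 3.3.** *For all $v$, $\|v\|_X\le C(\sqrt d\,|v|+dN_0(v))$. In particular, $\|v\|_X\le Cd|v|$.*

*Proof.* Let $v\ne0$ and $A=N_0(v)+|v|/d$. By (3.1) and the bound on the variance,
$$|\langle\kappa_k,v^{\otimes k}\rangle|\le(k-1)!\,A^{k-2}|v|^2\qquad(2\le k\le d).$$
Now $\|v\|_X^d/d!$ is the coefficient of $z^d$ in $\exp\big(\sum_{k=2}^d\langle\kappa_k,v^{\otimes k}\rangle z^k/k!\big)$. Evaluating the majorant series at $z=(2A+|v|/\sqrt d)^{-1}$ gives
$$\|v\|_X^d\le d!\,z^{-d}\exp\Big(z^2|v|^2\sum_{k\ge2}2^{2-k}/k\Big)\le(ed/z)^d.\qquad\square$$

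For a large constant $C_1$, set
$$\lambda=C_1\big(\sqrt{\log n}+d^3\big),\qquad r=\sqrt d\,\lambda .$$

**Lemma 3.4.** *For every $s\ge0$ and $y$, $\Pr[N_{s+1}(y+G)\le N_s(y)+\lambda]\ge0.9$. In particular, $\Pr[N_1(G)\le\lambda]\ge0.9$.*

*Proof.* Let $S$ be symmetric, with $\|S\|\le1$ and order between $b+2$ and $d$, where $b\ge1$. Let $q$ be the least even integer with $bq\ge\log n+7d$. Then $bq\le\log n+9d\le(\lambda/e)^2$. By (2.1), every flattening $M$ of $S$ satisfies $\|M\|_q^q\le|S|^2\le n$.

Fix a flattening of the indices that remain after $b$ contractions. Apply (G5) to $G_1,\dots,G_b$ in turn. Each application moves one index to the row group or to the column group, so
$$\mathbb E\|S[G_1\otimes\dots\otimes G_b]\|_q^q\le2^bq^{bq/2}n .$$
By (2.5) and Jensen's inequality, $\mathbb E\|S[H_b^1(G)]\|_q^q\le2^b(bq)^{bq/2}n$. Hence this flattening of $S[H_b^1(G)]$ has operator norm above $\lambda^b$ with probability at most $2^bne^{-bq}\le e^{-6d}$.

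Apply this to the normalizations of the tensors $T_k[H^s_{j-b}(y)]$. By symmetry there are at most $d^4$ choices of $k,j,b$ and a flattening. Outside an event of probability $d^4e^{-6d}\le0.1$, identity (2.2) therefore gives
$$\|T_k[H_j^{s+1}(y+G)]\|\le\sum_b\binom jbN_s(y)^{j-b}\lambda^b$$
for all $k$ and $j$. □

### 3.3 Removing the Noise

The next proposition converts many noisy points that pass the test into one short, noiseless point that passes it.

**Proposition 3.5.** *There is a constant $C_0$ with the following property. Let $R\ge\rho\ge1$ satisfy $\rho^3\ge C_0d^2R^2$, and let $Q$ be a closed convex set with*
$$\Pr[G\in Q\text{ and }N_1(G)\le\rho]\ge e^{-R^2}.$$
*Then there is a point $a$ with $|a|\le4R$, $\mathrm{dist}(a,Q)\le3\rho$ and $N_0(a)\le6\rho$.*

*Proof.* Put $L=R^2/\rho$. The hypotheses imply $L\ge R\ge\rho\ge d$. Let $D_s(y)=\max\{N_s(y),\mathrm{dist}(y,Q)\}$. This function is nonnegative and $1$-Lipschitz. By (3.2) and the convexity of the distance,
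$$D_s(y)\le\mathbb ED_{s+t}(y+\sqrt t\,G)+C\sqrt{dt}. \tag{3.3}$$

*Step 1: an extremal tilt.* Define
$$U(s,h)=\log\mathbb E\exp\big(\langle h,\sqrt s\,G\rangle-LD_s(\sqrt s\,G)\big)\le|h|^2/2 .$$
Choose $(s,h)\in[0,1]\times\mathbb R^n$ to maximize
$$U(s,h)-|h|^2-4R^2(1-s).$$
The maximum exists by continuity and the upper bound on $U$. The value at $(1,0)$ is at least $-R^2-L\rho=-2R^2$. Writing $U=U(s,h)$, we conclude that
$$|h|\le2R,\qquad s\ge1/2,\qquad U\ge|h|^2-2R^2 .$$

For $\sigma\in[0,1]$ let $\psi_\sigma(y)=\langle h,y\rangle-LD_\sigma(y)$, which is $3L$-Lipschitz. Let $Y$ have density $e^{\psi_s-U}$ with respect to $\mathcal N(0,sI)$, and put $a=\mathbb EY$. Stationarity in $h$ gives $a=2h$, so $|a|\le4R$. Also
$$\mathbb Ee^{LD_s(Y)}=e^{s|h|^2/2-U}\le e^{2L\rho}.$$
Thus $\Pr[D_s(Y)>2\rho+x]\le e^{-Lx}$, and
$$\|D_s(Y)\|_{L^d}\le2\rho+d/L\le3\rho. \tag{3.4}$$
Jensen's inequality gives $\mathrm{dist}(a,Q)\le3\rho$. It remains to bound $N_0(a)$.

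*Step 2: a small part of $Y$ is nearly Gaussian.* Let $t=\eta/L$, where $\eta\le1/4$ is a small universal constant, and put $\ell=3L\sqrt t$. Realize $Y=V+\sqrt t\,Z$, where $(V,Z)$ has density $e^{\psi_s(v+\sqrt tz)-U}$ with respect to $\mathcal N(0,(s-t)I)\otimes\gamma$.

Let $p$ be the density of $Z$ with respect to $\gamma$, and let $\mu(z)=\mathbb E[V\mid Z=z]$. Then $\log p$ is $\ell$-Lipschitz. Differentiating the Gaussian convolution that defines $p$ gives
$$\nabla\log p(z)=\sqrt t\,\mu(z)/(s-t).$$
Set $\Delta(v,z)=\psi_s(v+\sqrt tz)-\psi_{s-t}(v)$. For all $g,z\in\mathbb R^n$ we have the identity
$$e^{U(s-t,h+g)}=e^U\,p(z)\,\mathbb E\big[e^{\langle g,V\rangle-\Delta(V,z)}\mid Z=z\big].$$
Maximality gives $U(s-t,h+g)\le U+\langle g,a\rangle+|g|^2+4R^2t$. Apply Jensen's inequality to the identity and take $g=(\mu(z)-a)/2$. This yields
$$\tfrac14|\mu(z)-a|^2\le4R^2t-\log p(z)+\mathbb E[\Delta(V,z)\mid Z=z]. \tag{3.5}$$

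Let $z_0=\sqrt t\,a/s$, so that $|z_0|\le3\ell$. Let $f(z)=p(z)e^{-\langle z_0,z\rangle+|z_0|^2/2}$ be the density of $Z$ with respect to $\mathcal N(z_0,I)$. Then $\log f$ is $4\ell$-Lipschitz, and
$$\nabla\log f(z)=\frac{\sqrt t}{s-t}\Big(\mu(z)-a+\frac{t}{s}\,a\Big). \tag{3.6}$$

Write $\mathbb E^*$ for expectation after reweighting the law of $(V,Z)$ by $f(Z)/\mathbb Ef(Z)$. This does not change the law of $V$ given $Z$. After reweighting, both the law of $Z$ and its law given $V=v$ have $5\ell$-Lipschitz log-densities with respect to $\gamma$.

Since $\mathbb Ep(G)=1$, (G2) gives $-\mathbb E\log p(G)\le\ell^2/2$. The function $\Delta(v,\cdot)$ is $\ell$-Lipschitz, and (3.3) gives $\mathbb E\Delta(v,G)\le CL\sqrt{dt}$. So (G3) yields
$$\mathbb E^*[-\log p(Z)]\le6\ell^2,\qquad\mathbb E^*\Delta(V,Z)\le CL\sqrt{dt}+5\ell^2 .$$
Averaging (3.5) gives $\mathbb E^*|\mu(Z)-a|^2\le C(L^2t+d)$. Since $s-t\ge1/4$ and $d\le L$, equation (3.6) implies
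$$\mathbb E^*|\nabla\log f(Z)|^2\le C(L^2t^2+dt)\le C(\eta^2+\eta)\le\tfrac12$$
for small $\eta$.

In terms of $\gamma_0=\mathcal N(z_0,I)$, this says that $\int|\nabla f|^2d\gamma_0\le\frac12\int f^2d\gamma_0$. The Gaussian Poincaré inequality now gives $\int f^2d\gamma_0-1\le\frac12\int f^2d\gamma_0$. Hence $\mathrm{Var}_{\gamma_0}f\le1$. By (2.4), $|\mathbb EH_b^1(Z-z_0)|\le\sqrt{b!}$ for all $b\ge1$.

*Step 3: passing to the mean.* The density of $(V,Z)$ depends only on $Y$. So, given $Y$, the vector $Z$ has the usual conditional law $\mathcal N(\sqrt t\,Y/s,(1-t/s)I)$. By (2.3) and scaling,
$$\mathbb E[H_b^1(Z-z_0)\mid Y]=(\sqrt t/s)^bH_b^s(Y-a).$$
Therefore $M_b=\mathbb EH_b^s(Y-a)$ satisfies $|M_b|\le\sqrt{b!}\,t^{-b/2}$. Take $C_0\ge1/\eta$. Then for $1\le b\le j\le d$,
$$\binom jb|M_b|\le(d/\sqrt t)^b\le\rho^b .$$

For $1\le j\le k-2$, identity (2.2) gives
$$\mathbb E\,T_k[H_j^s(Y)]=T_k[a^{\otimes j}]+\sum_{b=1}^j\binom jbT_k[a^{\otimes(j-b)}\otimes M_b].$$
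The left side has norm at most $(3\rho)^j$ by (3.4). Induction on $j$, starting from $\|T_k\|\le1$ and using (2.1), shows that
$$\|T_k[a^{\otimes j}]\|\le(3\rho)^j+\sum_{b=1}^j(6\rho)^{j-b}\rho^b\le(6\rho)^j .$$
Thus $N_0(a)\le6\rho$. □

### 3.4 Soundness of the Test

In the next lemma, $v$ may depend arbitrarily on $g$.

**Lemma 3.6.** *There is a set $\mathcal E$ with $\gamma(\mathcal E)\ge0.8$ such that every $g\in\mathcal E$ satisfies $N_1(g)\le\lambda$, and*
$$|v|\le r\ \text{ and }\ N_1(g+v)\le2\lambda\quad\Longrightarrow\quad\|v\|_X\le C\sqrt d\,r .$$

*Proof.* Let $K=\{z:\langle z,v\rangle\le\|v\|_X\text{ for all }v\}$. Then $\|v\|_X=\max_{z\in K}\langle z,v\rangle$, and Lemma 3.3 gives $|z|\le Cd$ on $K$. Put $\Theta=C_2d\lambda=C_2\sqrt d\,r$ for a large constant $C_2$. For $z\in K$ define
$$A_z=\{y:N_2(y)\le3\lambda,\ |\langle z,y\rangle|\ge\Theta\},$$
$$B_z=\{g:\text{some }v\text{ with }|v|\le r\text{ has }N_1(g+v)\le2\lambda\text{ and }|\langle z,g+v\rangle|\ge\Theta\}.$$

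We first claim that $\Pr[\sqrt2\,G\in A_z]\le2e^{-9r^2}$. Otherwise, by symmetry and scaling, Proposition 3.5 applies with $\rho=3\lambda$, $R=3r$ and $Q=\{y:\langle z,y\rangle\ge\Theta/\sqrt2\}$. Its numerical hypothesis holds once $C_1\ge C_0$. By Lemma 3.3, the resulting point $a$ satisfies
$$\Theta/\sqrt2-9\lambda|z|\le\langle z,a\rangle\le\|a\|_X\le Cd\lambda .$$
This is false for large $C_2$, which proves the claim.

Next, let $g\in B_z$ have witness $v$. By Lemma 3.4 and the symmetry of $G'$, we have $\Pr[g+v+G'\in A_z]\ge0.4$. Then (G1) gives $\Pr[g+G'\in A_z]\ge0.16e^{-r^2}$. Integrating over $g$ and using the claim, we obtain
$$\gamma(B_z)\le13e^{-8r^2}\le e^{-7r^2}. \tag{3.7}$$

Now let $v_1,\dots,v_M$ have length at most $r$ and satisfy $\|v_i-v_j\|_X>2\Theta$ for $i\ne j$. By Lemma 3.4 and (G1), the sets $E_i=\{g:N_1(g+v_i)\le\lambda\}$ have measure at least $0.81e^{-r^2}$. If $z\in K$ attains $\|v_i-v_j\|_X$, then $E_i\cap E_j\subseteq B_z$. Inclusion–exclusion gives
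$$1\ge0.81Me^{-r^2}-M^2e^{-7r^2}.$$
This fails for $M=\lceil2e^{r^2}\rceil$. So a maximal such family has fewer than $\lceil2e^{r^2}\rceil$ members, and every $v$ with $|v|\le r$ satisfies $\|v-v_i\|_X\le2\Theta$ for some $i$.

For this family choose $z_i\in K$ with $\langle z_i,v_i\rangle=\|v_i\|_X$, and set
$$\mathcal E=\{g:N_1(g)\le\lambda\}\setminus\bigcup_iB_{z_i}.$$
Lemma 3.4 and (3.7) give $\gamma(\mathcal E)\ge0.8$.

Let $g\in\mathcal E$, $|v|\le r$ and $N_1(g+v)\le2\lambda$. Choose $i$ with $\|v-v_i\|_X\le2\Theta$. Since $g\notin B_{z_i}$, both $|\langle z_i,g\rangle|$ and $|\langle z_i,g+v\rangle|$ are less than $\Theta$. Thus $\|v_i\|_X\le\langle z_i,v\rangle+2\Theta\le4\Theta$, and $\|v\|_X\le6\Theta$. □

### 3.5 Random Contractions and the Covering Algorithm

A failed test will produce a tensor correlated with the unknown residual. The next lemma extracts a useful direction from it.

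**Lemma 3.7.** *Let $S$ be symmetric of order $b\ge1$ with $|S|\le1$. Suppose $|\langle S,w^{\otimes b}\rangle|\ge\delta^b$ for a unit vector $w$ and some $\delta\in(0,1/2]$. Then $u=S[G_1\otimes\dots\otimes G_{b-1}]$ satisfies $|\langle u,w\rangle|>\delta^2|u|/2$ with probability at least $\exp(-Cb/\delta^4)$.*

*Proof.* Assume $w=e_1$ and put $\alpha=\delta^{-4}$. Let $\Phi(x)=\sum_IS_I^2x^{\#I}$, where $\#I$ counts the entries of the index tuple $I$ that equal $1$. Then $\Phi(1)\le1$ and $\Phi(\alpha)\ge\delta^{2b}\alpha^b=\alpha^{b/2}$. Since $\log\Phi(e^x)$ is convex, $\alpha\Phi'(\alpha)\ge b\Phi(\alpha)/2$.

Let $\tilde u$ be defined like $u$, with each $G_i$ shifted by $\sqrt{\alpha-1}\,e_1$. The shifted vectors have second moment matrix $\mathrm{diag}(\alpha,1,\dots,1)$. Using the symmetry of $S$,
$$\mathbb E|\tilde u|^2\le\Phi(\alpha),\qquad\mathbb E\tilde u_1^2=\Phi'(\alpha)/b\ge\Phi(\alpha)/(2\alpha).$$
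So $W=\tilde u_1^2-|\tilde u|^2/(4\alpha)$ has mean at least $\Phi(\alpha)/(4\alpha)$. By (G4) and Minkowski's inequality, $\mathbb EW^2\le\mathbb E|\tilde u|^4\le9^b\Phi(\alpha)^2$. Cauchy–Schwarz gives $\Pr[W>0]\ge9^{-b}/(16\alpha^2)$. Finally, remove the shift, whose squared length is at most $b\alpha$, using (G1). □

*Proof of Theorem 3.1.* Put $\delta=1/(2d^{3/2})$ and $\tau=\delta^3r/2$. One *trial* draws $y\sim\gamma$, sets $c=0$, and performs the following round while $N_1(y-c)>2\lambda$.

1. Let $x=y-c$ and $\nu=N_1(x)$. Find $k,j$ attaining $\nu$. Using a singular value decomposition, find a tensor $W$ with $|W|=1$ and $\langle T_k[H_j^1(x)],W\rangle=\nu^j$.
2. Choose $b\in\{1,\dots,j\}$ uniformly, and form the order-$b$ tensor $S_b=\nu^{b-j}\,T_k[H_{j-b}^1(x)\otimes W]$.
3. Draw $u$ from $S_b$ as in Lemma 3.7, and add $\pm\tau u/|u|$ to $c$, with a random sign.

The trial outputs $c/r$ when the loop ends. It is discarded if $u=0$ or if it needs more than $4\delta^{-6}$ rounds.

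Fix $\xi$ with $|\xi|\le1$. By (G1) and Lemma 3.6, the vector $g=y-r\xi$ lies in $\mathcal E$ with probability at least $0.64e^{-r^2}$. Condition on such a $y$. Write $v=r\xi-c$, so that $x=g+v$.

Consider a round that begins with $|v|\le r$. By (2.1), $|S_b|\le1$ for every $b$. Since $N_1(x-v)=N_1(g)\le\lambda<\nu/2$, identity (2.2) gives
$$\Big|\nu^j+\sum_{b=1}^j\binom jb\nu^{j-b}\langle S_b,(-v)^{\otimes b}\rangle\Big|\le\nu^j/2 .$$
As $\sum_{b=1}^j3^{-b}<1/2$, some $b$ satisfies
$$|\langle S_b,v^{\otimes b}\rangle|\ge(\nu/3d)^b\ge(\delta r)^b .$$
It follows that $|v|\ge\delta r$, and that Lemma 3.7 applies with $w=v/|v|$. So with probability $2^{-\mathrm{poly}(d)}$, the signed unit vector of step 3 has inner product at least $\tau$ with $v$. In that case $|v|^2$ decreases by at least $\tau^2$.

There can be at most $r^2/\tau^2=4\delta^{-6}$ such rounds in succession. Hence, with conditional probability $2^{-\mathrm{poly}(d)}$, the loop ends with $|v|\le r$ and $N_1(g+v)\le2\lambda$. Lemma 3.6 then gives $\|\xi-c/r\|_X\le C\sqrt d$. Since $r^2=O(d\log n+d^7)$, a trial succeeds for $\xi$ with probability at least $p_0=n^{-O(d)}2^{-\mathrm{poly}(d)}$.

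Let $\mathcal L$ collect the outputs of $Cn\log d/p_0$ independent trials. With probability $0.99$, some trial succeeds for each point of a fixed Euclidean $d^{-1/2}$-net of the unit ball of size at most $(3\sqrt d)^n$. The bound $\|v\|_X\le Cd|v|$ extends the conclusion to the whole ball. □

## 4 Learning Functions of Halfspaces

We now combine Theorem 3.1 with the following approximation result.

**Theorem 4.1.** *Let $X$ be as in Theorem 1.2 and $0<\varepsilon<1$. There is $\Omega=\Theta(\beta m\log^2(2m)/\varepsilon)$ such that every function $f$ of $m$ halfspaces has a real approximator*
$$F(x)=\int_{|\xi|\le\Omega}e^{i\langle\xi,x\rangle}\,d\nu(\xi)$$
*with $\mathbb E|f(X)-F(X)|\le\varepsilon$, where the complex measure $\nu$ has total variation at most $e^{O(\Omega)}$.*

### 4.1 Band-Limited Approximators

*Proof of Theorem 4.1.* Let $J=\lceil\log_2m\rceil$, $q=J+2$ and $\Gamma=8q$. Let $W=2qW_0$, where $W_0$ has density proportional to $(\sin t/t)^{2q}$. The Fourier transform of the density of $W$ is supported in $[-1,1]$. Since $\int(\sin t/t)^{2q}dt\ge2\cdot2^{-q}$, we have
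$$\mathbb E(|W|-\Gamma)_+\le2q\cdot2^q\int_4^\infty t^{1-2q}dt\le32\cdot8^{-q}\le1/m .$$

Put $\eta=\varepsilon/18$ and $t_i(x)=\langle w_i,x\rangle-\theta_i$. Set
$$\omega_l=2^l\beta\Gamma/\eta\quad(0\le l\le J),\qquad B=m(J+1)/\eta,\qquad\Omega=m(J+1)\omega_0 .$$
A *probe* of halfspace $i$ at level $l$ costs $\omega_l$ and computes $t'=t_i(x)+W/\omega_l$, with a fresh copy of $W$. It aborts if $|t'-\mathbb Et_i(X)|>B$. Otherwise it reports $\mathrm{sign}(t')$ if $|t'|>\Gamma/\omega_l$, and is inconclusive if not.

Consider the procedure that probes each halfspace at levels $0,1,\dots$ until a sign is reported. It aborts if a probe aborts, if level $J$ is inconclusive, or if the next probe would take the total cost above $\Omega$. It outputs $0$ on aborting, and otherwise outputs $g$ of the reported signs. Let $F(x)$ be its expected output.

To bound the error, draw $X$ and all $m(J+1)$ possible probes in advance. There are four ways to fail.

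- *Some probe aborts.* Since $\mathbb E|t'-\mathbb Et_i(X)|\le2$, this has probability at most $2m(J+1)/B=2\eta$.
- *Some reported sign is wrong.* At level $l$ this requires $\omega_l|t_i(X)|\le|W|-\Gamma$, which has probability at most $2\beta/(m\omega_l)$. The total is at most $4\beta/\omega_0\le\eta$.
- *Some probe at level $J$ is inconclusive.* A level-$l$ probe is inconclusive with probability at most $2\beta\Gamma/\omega_l=2\eta2^{-l}$. The total at level $J$ is at most $2\eta$.
- *The budget is exceeded.* The level-$0$ probes cost $m\omega_0$. The others have expected total cost at most $m\sum_{l=1}^J\omega_l\cdot2\beta\Gamma/\omega_{l-1}=4\eta Jm\omega_0$. By Markov's inequality this failure has probability at most $4\eta$.

Therefore $\mathbb E|f(X)-F(X)|\le2\cdot9\eta=\varepsilon$.

As a function of $t_i(x)$, the probability of each non-aborting outcome of a probe is a convolution: the indicator of an interval of length at most $2B$, convolved with the density of $W/\omega_l$. It is thus a superposition of frequencies in $[-\omega_l,\omega_l]$, with total mass at most $B\omega_J$.

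The probability of a non-aborting transcript is a product of at most $m(J+1)$ such functions. Its frequencies in $\mathbb R^n$ have length at most the cost of the transcript, which is at most $\Omega$. Finally, $F$ is a signed sum over at most $(2J+2)^m$ transcripts. Its total mass is therefore at most
$$(2J+2)^m(B\omega_J)^{m(J+1)}=e^{O(\Omega)}.\qquad\square$$

### 4.2 Regression on Modulated Polynomials

*Proof of Theorem 1.2.* Take $\Omega$ from Theorem 4.1, and let $d$ be the least even integer above $C_3\Omega^2$, for a large constant $C_3$. Compute $\mathcal L$ by Theorem 3.1. Let $\mathcal F$ be the real span of the functions
$$x^I\cos\langle c,x\rangle,\qquad x^I\sin\langle c,x\rangle\qquad(c\in\Omega\mathcal L,\ \deg x^I<d).$$
There are $n^{O(d)}2^{\mathrm{poly}(d)}$ of these.

For $|\xi|\le\Omega$, let $c$ be the first element of $\Omega\mathcal L$ for which $v=\xi-c$ satisfies $\|v\|_X\le C\sqrt d\,\Omega\le d/2e$. Define
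$$P_\xi(x)=e^{i\langle c,x\rangle}\,e^{i\langle v,\mathbb EX\rangle}\sum_{j<d}\frac{(i\langle v,x-\mathbb EX\rangle)^j}{j!}.$$
Taylor's theorem gives
$$\mathbb E\big|e^{i\langle\xi,X\rangle}-P_\xi(X)\big|\le\|v\|_X^d/d!\le2^{-d}.$$
Given $f$, take $\nu$ from Theorem 4.1. The function $\mathrm{Re}\int P_\xi\,d\nu(\xi)$ lies in $\mathcal F$. Its $L^1(X)$ distance from $f$ is at most $\varepsilon+e^{O(\Omega)}2^{-d}\le2\varepsilon$. Apply Theorem 2.1 with fresh examples, and rescale $\varepsilon$. □

*Proof of Theorem 1.1.* Almost surely, $n+1$ samples determine the affine hull of the support. We may therefore assume that $X$ has a density. The fourth moments of a log-concave marginal are bounded in terms of its variance, so $\mathrm{poly}(n)$ samples estimate the covariance within a factor of $2$ in every direction.

After a linear change of variables, $c_0I\preceq\mathrm{Cov}(X)\preceq4c_0I$, for a small universal constant $c_0>0$ of our choice. The concept class is unchanged. Theorem 2.2 gives $C_P(X)\le1/2$.

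A log-concave variable of variance $\sigma^2$ has density at most $1/\sigma$ [LV]. So Theorem 1.2 applies with $\beta=c_0^{-1/2}$. □

## 5 The Exponent Is Nearly Optimal

We use the following theorem of [DKPZ]. Suppose that no polynomial of degree less than $D$ is within $2\varepsilon$ of $f:\mathbb R\to\{\pm1\}$ in Gaussian $L^1$. Consider a class that contains $f(\langle w,x\rangle)$ for all unit vectors $w$. For large $n$, a statistical query algorithm that learns this class to error $\mathsf{opt}+\varepsilon$ under $\gamma$ needs either $2^{n^{\Omega(1)}}$ queries or tolerance $n^{-\Omega(D)}$.

For one halfspace, [DKPZ] applies this with $D=\Omega(1/\varepsilon^2)$. The bound below is a variant of their bound for polynomial threshold functions, and we include it only for completeness.

**Proposition 5.1.** *For $m\ge2$ and $\varepsilon$ below a universal constant, some function of $m$ thresholds on $\mathbb R$ requires degree $\Omega(m^2/\varepsilon^2)$ for approximation within $2\varepsilon$ in Gaussian $L^1$.*

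*Proof.* Let $\omega=m/(8\varepsilon)$ and
$$\chi(t)=\mathrm{sign}(\sin\omega t)=\frac4\pi\sum_{l\text{ odd}}\frac{\sin l\omega t}{l}.$$
Let $f$ equal $1$ on the first $\lfloor m/2\rfloor$ intervals to the right of the origin on which $\chi=1$, and $-1$ elsewhere. These intervals lie in $[0,1]$, where the Gaussian density exceeds $0.24$. Since $\mathbb E\chi=0$, we get $\mathbb E[f\chi]\ge m/(2\omega)=4\varepsilon$.

Suppose $P$ has degree $D\le\omega^2/16$ and $\mathbb E|f-P|\le2\varepsilon$. Then $\mathbb E[P\chi]\ge2\varepsilon$. By (G4) and Hölder's inequality, $\|P\|_2\le3^D\|P\|_1\le2\cdot3^D$. The projection of $e^{iut}$ onto polynomials of degree at most $D$ has squared norm
$$e^{-u^2}\sum_{j\le D}u^{2j}/j!\le e^{D-u^2/2}.$$
Summing over $u=l\omega$ gives $|\mathbb E[P\chi]|\le Ce^{2D-\omega^2/4}\le Ce^{-\omega^2/8}$. This is less than $2\varepsilon$ for small $\varepsilon$, a contradiction. □
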